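\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage{fullpage}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}[section]
\newtheorem{fact}[thm]{Fact}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{deffo}[thm]{Definition}
\newtheorem{remm}[thm]{Remark}
\numberwithin{equation}{section}

\title[Discontinuity of the Liouville entropy]{Discontinuity of the Liouville entropy for geodesic flows on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the entropy of the geodesic flow of a closed surface, with respect to Liouville measure, as a function of the Riemannian metric. We prove that this function is not continuous in the $C^\infty$ topology. Every metric with a non-hyperbolic closed geodesic is a $C^\infty$ limit of points of discontinuity, at which the entropy drops under arbitrarily small conformal perturbations. As an application, a geodesic flow is Anosov if and only if the Liouville entropy is continuous throughout some $C^2$ neighborhood of the metric. The drop is caused by a perturbation which makes most orbits of a chaotic region retrace their past in a second copy of that region.
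\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Main results}

Let $M$ be a closed connected oriented surface and $g$ a smooth Riemannian metric on $M$. The geodesic flow $\phi^g_t$ preserves the normalized Liouville measure $m_g$ on the unit tangent bundle. The \emph{Liouville entropy} $h(g)$ is the Kolmogorov--Sinai entropy of $\phi_1^g$ with respect to $m_g$. By Pesin's formula it is an average of Lyapunov exponents:

\begin{thm}[\cite{Pesin}]\label{pesinformula}
For every smooth metric $g$,
\[ h(g)=\int \lim_{t\to\infty}\frac1t\log\|D\phi^g_t(v)\|\,dm_g(v). \]
\end{thm}

By subadditivity, $h$ is therefore upper semi-continuous. On the open set of metrics with Anosov geodesic flow it is continuous, and even differentiable along smooth families \cite{KW,Contreras}. The \emph{topological} entropy is continuous on the whole space of metrics on $M$ with the $C^\infty$ topology, by work of Katok, Yomdin and Newhouse \cite{Katok80,Yomdin,Newhouse}. We show that the Liouville entropy is not, and that the failure is widespread. Recall that a closed geodesic is \emph{non-hyperbolic} if the eigenvalues of its linearized Poincar\'e map lie on the unit circle.

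\begin{thm}\label{main}
Let $g$ have a non-hyperbolic closed geodesic. Then every $C^\infty$ neighborhood of $g$ contains a metric $g_*$ for which there are metrics $g_k$, conformal to $g_*$, with
\[ g_k\to g_* \text{ in } C^\infty \qquad\text{and}\qquad \limsup_{k\to\infty}h(g_k)<h(g_*). \]
\end{thm}

In particular, points of discontinuity accumulate at every flat torus and at the round sphere, so that some of them are positively curved. Together with known results on stability, Theorem \ref{main} identifies the metrics near which no discontinuity occurs.

\begin{thm}\label{dichotomy}
For a smooth metric $g$ on $M$ the following are equivalent:
\begin{enumerate}
\item the geodesic flow of $g$ is Anosov;
\item $h$ is continuous, for the $C^\infty$ topology, at every smooth metric in some $C^2$ neighborhood of $g$.
\end{enumerate}
In particular $h$ has points of discontinuity for every $M$. On the sphere and on the torus they are $C^2$ dense in the space of all metrics.
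\end{thm}

\begin{remm}
Interpolating along a rapidly convergent subsequence of the $g_k$ gives a smooth one-parameter family of conformal metrics along which $h$ is discontinuous. On the other hand, the points of continuity are residual, by upper semi-continuity. We obtain no useful lower bound on the size of the jumps, and we say nothing about real-analytic families.
\end{remm}

The proof passes through maps of the disc. Let $\G$ be the group of smooth area-preserving diffeomorphisms of $\R^2$ with compact support in the open unit disc $\D$, with the $C^\infty$ topology. For $f\in\G$, let $\Lambda(f)$ be the integral of the top Lyapunov exponent of $f$ with respect to area.

\begin{deffo}
A map $f\in\G$ is \emph{fragile} if there are $f_k\to f$ in $\G$ with $\limsup_k\Lambda(f_k)<\Lambda(f)$.
\end{deffo}

We construct one fragile map (Proposition \ref{echo}), and deduce that there are fragile maps arbitrarily close to the identity (Proposition \ref{nearid}). We then implant them in a return map of the geodesic flow (Proposition \ref{realize}). Since fragile maps form a meager set, the last two steps have to be exact: approximating a fragile map would not be enough.

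\subsection{Background on the continuity of Lyapunov exponents}

We refer to Viana's survey \cite{Viana} for the general continuity problem. For random matrix products, Kifer \cite{Kifer} observed that a rare exchange of the expanding and contracting directions can destroy a positive exponent. The same principle underlies the Ma\~n\'e--Bochi theorem \cite{Bochi}, by which a $C^1$ generic area-preserving surface diffeomorphism is Anosov or has zero exponents almost everywhere. Our example is a nonlinear form of Kifer's. Bessa and Varandas \cite{BV} showed that the metric entropy of divergence-free vector fields is discontinuous in the $C^1$ topology. In that setting they asked for a characterization of the points of continuity, and whether the points of discontinuity are dense. Theorems \ref{main} and \ref{dichotomy} address the density question for Riemannian geodesic flows and $C^\infty$ perturbations.

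The perturbations used in the $C^1$ theory are large in $C^2$. In higher regularity, Wang and You \cite{WY} found discontinuities for smooth quasi-periodic linear cocycles, where the cocycle can be changed without changing the base dynamics. For smooth surface diffeomorphisms, Buzzi, Crovisier and Sarig \cite{BCS} bound the discontinuity of the exponents along a sequence of ergodic measures by that of the entropy; see also \cite{Buzzi}. These results do not decide whether a drop occurs for the Liouville measure, and we know of no earlier example of a drop under $C^\infty$ perturbation of a Riemannian metric on a surface.

\subsection{Prescribing return maps}

At a point of discontinuity the entropy is positive, and positivity alone is hard to obtain by a small perturbation. Katok \cite{Katok79} built a map of the disc with positive metric entropy, and his slow-down construction is the building block of Section \ref{echosec}. Berger and Turaev \cite{BT} proved Herman's conjecture that there are such maps near the identity. Their work rests on Turaev's approximation of symplectic maps by compositions of H\'enon-like maps \cite{Turaev}, and on \cite{GT}. Berger, Gourmelon and Helfter \cite{BGH} realized arbitrary diffeomorphisms exactly as renormalizations of maps near the identity, without preserving area. Section \ref{renormsec} uses ideas from these papers, namely decomposition into shears and realization by consecutive plugs. We add a quantitative approximation, which lets us remove the remaining error while preserving area.

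For Finsler metrics, return maps can be prescribed by perturbations which are local in phase space \cite{BI}. A Riemannian perturbation affects every direction through its support. Klingenberg and Takens \cite{KT} showed that finite jets of a return map can nevertheless be controlled. The recent preprints \cite{Round,Rich} obtain Riemannian metrics with positive Liouville entropy near the round sphere, and they are the results closest to Theorem \ref{main} that we know. We claim no priority for the principle of transplanting maps of the disc into Riemannian geodesic flows. We need a version which applies near a general closed geodesic and is continuous in the map, and we prove it in Section \ref{realsec}.

\subsection{Outline of the paper}

Section \ref{prelimsec} collects facts on integrated exponents and describes two elementary perturbations of a flow in a thin channel. Section \ref{echosec} uses them to build a fragile map, and Section \ref{renormsec} uses them again to move that map close to the identity. In Section \ref{realsec} we realize perturbations of a return map by conformal metrics, by means of the Nash--Moser theorem. Theorems \ref{main} and \ref{dichotomy} are proved in Section \ref{applsec}.

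\section{Preliminaries and basic perturbations}\label{prelimsec}

\subsection{Conventions}
All maps and metrics are $C^\infty$, and area-preserving maps preserve orientation. We write $D_R$ for the closed disc of radius $R$ about $0\in\R^2$. A Hamiltonian $H$ generates the vector field $X_H$ given by $\dot x=\partial_yH$, $\dot y=-\partial_xH$. If $\|H\|_{C^{r+1}}\le 1$, its time-one map is within $O_r(\|H\|_{C^{r+1}})$ of the identity in $C^r$.

An area-preserving embedding $G:(x,y)\mapsto(x',y')$ of a disc which is $C^1$ close to the identity has, on a slightly smaller disc, a \emph{generating function} $W(x,y')$. It is determined up to a constant by
\[ x'-x=\partial_{y'}W,\qquad y-y'=\partial_xW. \]
Conversely, every $C^2$ small $W$ defines such a map, and $\|G-\id\|_{C^r}$ is comparable to $\|dW\|_{C^r}$ when either is small. Multiplying $W$ by a cutoff extends the restriction of $G$ to a smaller disc to a compactly supported area-preserving map, with a comparable bound. If a family satisfies $\partial_\ve G_\ve=DG_\ve\cdot X_k$, then the Hamilton--Jacobi equation reads
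\begin{equation}\label{HJ}
\partial_\ve W_\ve(x,y')=k(x,y)+\text{const}.
\end{equation}

\subsection{Integrated Lyapunov exponents}
Let $f$ be a diffeomorphism of a compact manifold preserving a smooth volume $m$, and let $\lambda(f,z)$ be its top Lyapunov exponent at $z$. For an invariant measurable set $U$, the subadditive ergodic theorem gives
\[ \Lambda(f,U):=\int_U\lambda(f,z)\,dm(z)=\inf_{n\ge1}\frac1n\int_U\log^+\|Df^n\|\,dm. \]

\begin{lem}\label{usc}
Let $f_k\to f$ in $C^1$, where $f_k$ preserves a volume $m_k$ and the densities $dm_k/dm$ tend uniformly to $1$. Let $U_k$ be $f_k$-invariant and $U$ be $f$-invariant, with $m(U_k\setminus U)\to0$. Then $\limsup_k\Lambda(f_k,U_k)\le\Lambda(f,U)$.
\end{lem}
\begin{proof}
For fixed $n$ we have $\Lambda(f_k,U_k)\le\frac1n\int_U\log^+\|Df_k^n\|\,dm_k+O(m(U_k\setminus U))$. Let $k\to\infty$ and take the infimum over $n$.
\end{proof}

The exponent vanishes at almost every periodic point, since $Df^n$ is the identity at density points of $\{f^n(z)=z\}$. It also vanishes almost everywhere for the time-one map of an autonomous area-preserving flow on a compact surface. Indeed, the flow direction has zero exponent at recurrent non-singular points, and the singular points are fixed. We will also use the following consequence of Pesin theory.

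\begin{fact}[{\cite{Pesin}, \cite[Corollary 6.1.4]{LY}}]\label{unstable}
Let $f$ be an area-preserving diffeomorphism of a closed surface, and $Z$ an invariant set of positive area on which $\lambda(f,\cdot)>0$. Through almost every $z\in Z$ passes a $C^1$ local unstable curve. Its tangent at $z$ is exponentially contracted by $Df^{-n}$, and almost every point of the curve, for arc length, belongs to $Z$.
\end{fact}

\subsection{Kicks and drifts in a channel}
Let $v$ be a function on an interval or a circle with $0<\eta\le v\le2$. Let $\Phi$ be the time-one map of a Hamiltonian which equals $v(x)y$ in the strip $|y|<9/10$. Put
\begin{equation}\label{tY}
t=\int_{x_0}^x\frac{dx'}{v(x')},\qquad Y=\frac{v(x)y}{\eta}.
\end{equation}
In the strip the flow is $\dot t=1$, $\dot Y=0$, and $|y|\le|Y|$. Hence $\Phi(t,Y)=(t+1,Y)$ when $|Y|\le3/4$. We say that an orbit has \emph{label} $(t,Y)$ along a part of the strip if its position there at time $n$ is $(t+n,Y)$. The next lemma changes labels by shears, vertically where the flow is fast and horizontally where it is slow. Its estimates are asserted when their right hand sides are small.

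\begin{lem}\label{channel}
\begin{enumerate}
\item \emph{(Kick.)} Suppose $v\equiv v_1$ on $\{|t-t_0|\le1/2\}$, and let $B\in C_c^\infty(-1/2,1/2)$. There is an area-preserving diffeomorphism $K$, supported in $\{|t-t_0|<1/2,\ |y|<9/10\}$, such that
\[ K(t,Y)=(t,\,Y+B'(t-t_0)) \]
whenever $Y$ and $Y+B'(t-t_0)$ lie in $[-3/4,3/4]$. Moreover $\|K-\id\|_{C^r}=O_r(\eta v_1^{-r-1}\|B\|_{C^{r+1}})$.
\item \emph{(Drift.)} Suppose $v\equiv\eta$ on an interval $I$ of length $d\le2$. Let $C\in C_c^\infty(-9/10,9/10)$ with $\eta(1+\|C'\|_\infty)<d/10$. There is an area-preserving diffeomorphism $K$, supported in $I\times(-9/10,9/10)$, such that an orbit of $\Phi K$ which enters $I$ with label $(t,Y)$, $|Y|\le3/4$, leaves it with label $(t+C'(Y),Y)$. Moreover $\|K-\id\|_{C^r}=O_r(\eta d^{-r-1}\|C\|_{C^{r+1}})$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), take the time-one map of $-\eta B(t(x)-t_0)\chi(y)$, where $\chi\in C_c^\infty(-9/10,9/10)$ equals $1$ on $[-4/5,4/5]$.

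For (2), let $\vartheta(x)$ pass from $0$ to $1$ within the middle third of $I$, and let $\Psi$ be the time-one map of $\eta\vartheta(x)C(y)$ on $\R\times(-9/10,9/10)$. Let $T(x,y)=(x+\eta,y)$. To the left of the middle third, $\Psi$ is the identity. At distance more than $\eta\|C'\|_\infty$ to its right, $\Psi(x,y)=(x+\eta C'(y),y)$. Both of these maps commute with $T$, so $K=T^{-1}\Psi T\Psi^{-1}$ is supported within $d/10$ of the middle third. There $\Phi=T$, so $\Phi K=\Psi T\Psi^{-1}$, whose orbits are the $\Psi$-images of the orbits of $T$. Since $Y=y$ and $dt=dx/\eta$ over $I$, the label changes as claimed. In both cases the estimate follows from the size of the Hamiltonian.
\end{proof}

\section{A fragile map of the disc}\label{echosec}

\begin{prop}\label{echo}
There are $f\in\G$ with $\Lambda(f)>0$ and $f_k\to f$ in $\G$ with $\Lambda(f_k)\to0$.
\end{prop}

We join a Katok map to a copy of its inverse by a neck. A first perturbation opens a thin stream through the neck in each direction, and almost every orbit then travels back and forth between the two copies. A second perturbation acts on one of the streams, so that most orbits entering the second copy undo what they have just done in the first.

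\subsection{Two Katok maps joined by a neck}
Let $A=\left(\begin{smallmatrix}5&2\\2&1\end{smallmatrix}\right)$. In suitable positively oriented orthonormal coordinates $s=(s_1,s_2)$ we have $A=\mathrm{diag}(e^\kappa,e^{-\kappa})$, with $\kappa>0$. Since $A$ is the identity modulo $2$, it fixes the four cone points of the sphere $(\R^2/\ell\Z^2)/\pm1$. Here $\ell$ is a large number, chosen below.

Fix a smooth function $w$ with $w=0$ on $(-\infty,0]$, $w''>0$ on $(0,1)$ and $w'=2\kappa$ on $[1,\infty)$. Centering $s$ at a cone point, define coordinates $a\ge0$ and $\vp\in\R/2\pi\Z$ by
\begin{equation}\label{polar}
|s|^2=\frac{2w(a)}{\kappa},\qquad \vp=2\arg s.
\end{equation}
Let $R_1$ be the value of $|s|$ at $a=1$. For $a\ge1$, the form $da\wedge d\vp$ is the Euclidean area form, and the Hamiltonian $w(a)\sin\vp$ generates the linear flow $\dot s=\kappa(s_1,-s_2)$. Choose $\ell$ so large that the discs of radius $e^{3\kappa}R_1$ about the points of $\frac\ell2\Z^2$ are disjoint, and that the segment
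\[ \Gamma=\{s_1=0,\ |s_2|\le2\ell\}\subset\R^2 \]
meets only the disc about $0$. This is possible because $\Gamma$ has irrational slope.

Replace each cone point by the circle $\{a=0\}$, and use $(a,\vp)$ as smooth coordinates and $da\wedge d\vp$ as area form near it. We obtain a sphere with four holes $X$. Let $F:X\to X$ be the time-one map of $w(a)\sin\vp$ in the four regions $|s|\le e^{2\kappa}R_1$, and let $F=A$ on the complement $V$ of the four regions $|s|<e^\kappa R_1$. The definitions agree on the overlap, because $|s|$ changes by a factor of at most $e^\kappa$ in unit time. Thus $F$ is an area-preserving diffeomorphism. This is the construction of \cite{Katok79}.

Let $N=[-13,13]\times\R/2\pi\Z$, with coordinates $(x,y)$. Attach $X$ to the left end of $N$, along the circle coming from the cone point $0$, by setting $a=-13-x$ and $\vp=\pi-y$. Attach a second copy $X'$ to the right end, so that
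\[ \sigma(x,y)=(-x,-y) \]
extends to an area-preserving involution exchanging $X$ and $X'$. On $X'$ we use the map $\sigma F^{-1}\sigma$. Near both ends of $N$, our maps are then generated by $w(|x|-13)\sin y$. We cap the six remaining holes with discs, on which all maps will be the identity. This is a smooth extension, since $w=0$ for $a\le0$. The result is a sphere $S$ with an area form.

Choose smooth functions $v_0(x)\ge0$, $\rho(x)\ge0$ and $\Theta(x,y)$, all even in $x$, as follows.
\begin{itemize}
\item $v_0=1$ on the \emph{fast zones} $[-10,-6]$, $[-2,2]$, $[6,10]$, and $v_0=0$ on the \emph{slow zones} $[-5,-3]$, $[3,5]$. For $|x|\ge11$, $v_0(x)=w(|x|-13)$. Also $v_0\le1$ on $[-13,13]$.
\item $\rho=1$ on $[0,11]$, $\rho\ge1/4$ on $[11,12]$, $\rho=1/4$ on $[12,13+\frac13]$, and $\rho=0$ on $[13+\frac23,\infty)$.
\item $\Theta$ is odd in $y$, and $\partial_y\Theta>0$ for $|y|<\pi/2$. We have $\Theta=\sin y$ if $|x|\ge12$ or $y\in[\pi/2,3\pi/2]$, and $\Theta=y$ if $|x|\le11$ and $|y|\le9/10$.
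\end{itemize}
For small $\eta\ge0$ put
\[ H_\eta(x,y)=\big(v_0(x)+\eta\rho(x)\big)\,\Theta(x,y). \]
Let $\Phi_\eta$ be the time-one map of $H_\eta$ on $N$ and on the two adjacent regions $|s|\le e^{2\kappa}R_1$. On the rest of $X$ and $X'$, let it be $F$ and $\sigma F^{-1}\sigma$. This is a smooth family of area-preserving diffeomorphisms of $S$. Since $H_\eta\circ\sigma=-H_\eta$,
\begin{equation}\label{reversible}
\sigma\Phi_\eta\sigma=\Phi_\eta^{-1}.
\end{equation}
We set $f=\Phi_0$. It preserves $X$, $N$ and $X'$. On $N$ it is the time-one map of a flow, so $\Lambda(f,N)=0$.

Let $\eta>0$. On $N$ we have $v_0+\eta\rho\ge\eta/4$, with equality near the ends. So $N\cap\{|H_\eta|<\eta/4\}$ consists of two bands
\[ N_+\subset\{|y|<\pi/2\},\qquad N_-\subset\{|y-\pi|<\pi/2\}. \]
Each is a union of trajectories which cross all of $N$, from left to right in $N_+$ and from right to left in $N_-$. Every point of $\partial N$ lies in one of the bands, except for the equilibria at $y=\pm\pi/2$. Hence an orbit can leave $X$ only through $N_+$, and can enter $X$ only through $N_-$.

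\subsection{Almost every orbit crosses the neck}

\begin{lem}\label{escape}
We have $\Lambda(f,X)>0$. For small $\eta>0$, the set $Z_\eta$ of points whose whole $\Phi_\eta$-orbit lies in $X$ has zero area.
\end{lem}
\begin{proof}
Let $\eta\ge0$ be small, so that $Z_0=X$. The set $Z_\eta$ is closed, and its points on $\partial X$ are fixed.

In the collar of $X$ adjacent to $N$, the Hamiltonian is $w_\eta(a)\sin\vp$, where $w_\eta(a)=w(a)+\eta\rho(13+a)$. The function $\rho(13+a)$ is locally constant for $a\in[0,1]\setminus[1/3,2/3]$, so $w_\eta''>0$ on $(0,1)$. In this collar we redefine $s$ by (\ref{polar}), with $w_\eta$ in place of $w$. This identifies the interior of $X$ with an open subset of $(\R^2/\ell\Z^2)/\pm1$ which omits the cone points. In all four collars the flow now has the form
\[ \dot s=\psi(|s|^2)\,(s_1,-s_2), \]
where $\psi$ equals $w'/2$ or $w'_\eta/2$. Thus $0<\psi\le\kappa$ and $\psi'\ge0$. The Lie derivative of the quadratic form $Q=ds_1^2-ds_2^2$ along this field is
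\[ 2\psi\,(ds_1^2+ds_2^2)+\psi'\,(d|s|^2)^2, \]
which is positive definite. So $D\Phi_\eta$ strictly increases $Q$ on non-zero tangent vectors at points of $Z_\eta\setminus\partial X$. On $V$ we have in addition $A^*Q\ge e^{2\kappa}Q$.

An orbit in $Z_\eta\setminus\partial X$ which never visits $V$ stays in one collar. There $|s_1|$ is strictly increasing unless $s_1=0$, so by Poincar\'e recurrence such orbits form a null set. Let $Z'$ be the invariant set of points of $Z_\eta$ which visit $V$ with positive frequency in both time directions. By Birkhoff's theorem, $Z'$ has full measure in $Z_\eta$. Along an orbit in $Z'$, the value of $Q$ on a vector with $Q>0$ grows exponentially, while $|Q|\le \mathrm{const}\,\|\cdot\|^2$ on $V$. Hence $\lambda(\Phi_\eta,\cdot)>0$ almost everywhere on $Z_\eta$. For $\eta=0$ this is the first assertion.

Now let $\eta>0$, and suppose that $Z'$ has positive area. Take $z\in Z'$ and a curve $W$ through $z$ as in Fact \ref{unstable}. Almost every point of $W$ lies in $Z'$, so $W\subset Z_\eta$. If $\xi\neq0$ is tangent to $W$ at $z$, the sequence $Q(D\Phi_\eta^{-n}\xi)$ is strictly decreasing, and it tends to $0$ along the visits to $V$. Hence $Q(\xi)>0$. Shrinking $W$, we may assume that it avoids $\partial X$ and that $Q>0$ on all its tangents. The same then holds for $W_n=\Phi_\eta^n(W)$, and monotone convergence gives $\int_{W_n}\sqrt Q\to\infty$.

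A lift of $W_n$ to $\R^2$ is a graph of slope at most $1$ in absolute value, over an $s_1$-interval of length at least $\int_{W_n}\sqrt Q$. Take $n$ so that this length exceeds $2\ell$. The point of the graph over the middle of the interval is within distance $\ell$ of some $b\in\ell\Z^2$, and so the graph meets $b+\Gamma$. Thus some point of $Z_\eta\setminus\partial X$ lies on the projection of $\Gamma$. By the choice of $\ell$, such a point moves along $\Gamma$ towards $0$. It moves first under $A$, and then along the line $\vp=\pi$ with $\dot a=-w_\eta(a)\le-\eta/4$. So it leaves $X$, a contradiction.
\end{proof}

\subsection{Reversing the stream}

\begin{proof}[Proof of Proposition \ref{echo}]
Let $\eta>0$ be small. On each band $N_\pm$, let $t$ be the flow time from $\{x=0\}$, and let $Y=H_\eta/\eta\in(-1/4,1/4)$. On $N_+\cap\{|x|\le11\}$ these are the coordinates (\ref{tY}) for $v=v_0+\eta$ and $x_0=0$. The involution $\sigma$ preserves each band, and acts on it by $(t,Y)\mapsto(-t,-Y)$. In particular it preserves the sets $\Sigma_\pm=N_\pm\cap\{|t|<1/2\}$.

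By recurrence, for almost every $p\in\Sigma_-$ the $\Phi_\eta$-orbit of $p$ passes through $X$ and then reaches $\Sigma_+$ for the first time, at a point $\Pi(p)$. Call this orbit segment the \emph{excursion} of $p$, and let $n(p)$ be the number of its points in $X$. By Lemma \ref{escape} and recurrence, almost every point of $X$ leaves $X$ in both time directions, so it lies on exactly one excursion. Therefore
\begin{equation}\label{kac}
\int_{\Sigma_-}n(p)\,dp=\area(X).
\end{equation}

Put $\ve=1/\log(1/\eta)$. For $c\in[0,1)$, call $z\in\Sigma_+$ \emph{good} if $t(z)\equiv c+\tau$ modulo $1$ for some $|\tau|\le1/2-\ve$. Let $E$ be the set of $p\in\Sigma_-$ for which $\Pi(p)$ and $\Pi(\sigma p)$ are both good. A given $z$ fails to be good for a set of $c$ of measure $2\ve$. By (\ref{kac}) and Fubini's theorem, we can therefore fix $c$ with
\begin{equation}\label{junk}
\int_{\Sigma_-\setminus E}n(p)\,dp\le4\ve\area(X).
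\end{equation}

Choose $B\in C_c^\infty(-1/2,1/2)$ with $B'(\tau)=\tau$ for $|\tau|\le1/2-\ve$ and $\|B\|_{C^j}=O_j(\ve^{-j})$. We obtain $f_\eta$ from $\Phi_\eta$ by five applications of Lemma \ref{channel}, one in each zone. They are listed below from left to right. The drifts are specified on $|Y|\le3/4$, and are extended with bounds independent of $\eta$ and $c$. The second column gives the label, with $t$ taken modulo $1$, of an orbit which arrives with label $(c+\tau,Y)$, where $|\tau|\le1/2-\ve$ and $|Y|<1/4$.
\[
\begin{array}{ll}
\text{kick by } B \text{ with } t_0\equiv c & (c+\tau,\ Y+\tau)\\
\text{drift with } C'(Y)=-Y & (c-Y,\ Y+\tau)\\
\text{kick by } 2B \text{ with } t_0\equiv c & (c-Y,\ \tau-Y)\\
\text{drift with } C'(Y)=-Y-2c\qquad & (-c-\tau,\ \tau-Y)\\
\text{kick by } B \text{ with } t_0\equiv -c & (-c-\tau,\ -Y)
\end{array}
\]
All second coordinates lie in $[-3/4,3/4]$, as the lemma requires. So if $z\in\Sigma_+$ is good, an $f_\eta$-orbit which enters $N_+$ along the $\Phi_\eta$-orbit of $z$ leaves it along the $\Phi_\eta$-orbit of $\sigma z$. The modifications are supported away from $X$, $X'$ and $N_-$. Their $C^r$ size is $O_r(\eta\ve^{-r-1})$, so $f_\eta\to f$ in $C^\infty$ as $\eta\to0$.

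Let $p\in E$, and write $\Pi(p)=\Phi_\eta^j(p)$. By (\ref{reversible}), $\Phi_\eta^j(\sigma\Pi(p))=\sigma p$, and this orbit segment is the $\sigma$-image of the excursion of $p$, run backwards. So the $f_\eta$-orbit of $p$ follows the excursion of $p$ through $X$, follows its $\sigma$-image through $X'$, and arrives at $\sigma p$. Since $\sigma p\in E$, the orbit then returns to $p$ in the same way. Thus $p$ is periodic.

Let $U_\eta$ be the set of non-periodic points of $f_\eta$. By (\ref{junk}), each of $U_\eta\cap X$ and $U_\eta\cap X'$ has area at most $4\ve\area(X)$. So $\area(U_\eta\setminus N)\to0$, and Lemma \ref{usc} gives
\[ \limsup_{\eta\to0}\Lambda(f_\eta,S)=\limsup_{\eta\to0}\Lambda(f_\eta,U_\eta)\le\Lambda(f,N)=0. \]
On the other hand, $\Lambda(f,S)>0$ by Lemma \ref{escape}. Finally, by Moser's theorem \cite{Moser}, the complement in $S$ of an interior point of a cap can be identified with $\D$ by a diffeomorphism of constant Jacobian. This carries $f$ and the $f_\eta$ into $\G$, with supports in a fixed compact set.
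\end{proof}

\section{Fragile maps near the identity}\label{renormsec}

\begin{prop}\label{nearid}
Every neighborhood of the identity in $\G$ contains a fragile map.
\end{prop}

We realize a given $f\in\G$ as the return map of a long closed channel to a small box. Lemma \ref{channel} produces any composition of shears, in a box whose size is polynomially small in the number of shears. An error which is smaller than a large enough power of that number can then be corrected inside the box.

\subsection{Fast approximation by shears}
A \emph{vertical shear} is a map $(z_1,z_2)\mapsto(z_1,z_2+b(z_1))$, and a \emph{horizontal shear} is a map $(z_1,z_2)\mapsto(z_1+b(z_2),z_2)$.

\begin{lem}\label{shears}
Let $f\in\G$ and $r,m\ge1$. There is $R\ge3$ such that for every $n\geq 1$ there is a composition $F_n$ of at most $Rn^3$ vertical and horizontal shears with the following properties:
\begin{enumerate}
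\item $\|F_n-f\|_{C^r(D_3)}\le Rn^{-m}$;
\item every initial part of the composition maps $D_3$ into $D_R$;
\item the functions defining the shears are bounded in $C^r([-R,R])$, independently of $n$.
\end{enumerate}
\end{lem}
\begin{proof}
By the theorems of Smale and Moser \cite{Smale,Moser}, $f$ is the time-one map of a Hamiltonian $H(\tau,z)$ with compact support in $(0,1)\times\D$. Extend $H$ to be $2\pi\Z^2$-periodic in $z$, which does not change the flow on $D_3$. Its Fourier series writes the suspended vector field on $\R\times\R^2$ as $\sum_{k\in\Z^2}X_k$. Here $X_0=\partial_\tau$, and for $k\ne0$ the field $X_k$ is the Hamiltonian field, in $z$, of a real function of $\tau$ and $k\cdot z$. For each $j$, the norms $\|X_k\|_{C^j}$ decay faster than any power of $|k|$. So $M_j=\sum_k\|X_k\|_{C^j}$ is finite, and discarding the terms with $|k|>n$ changes the time-one map by $O(n^{-m})$ in $C^r$.

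To the remaining $O(n^2)$ fields we apply the splitting formulas of Suzuki and Yoshida \cite{Suzuki,Yoshida}. Let $S_2(\delta)$ be the composition of their time-$\delta/2$ maps, taken in some order and then in the reverse order. Put
\[ S_{2j+2}(\delta)=S_{2j}(\theta_j\delta)\,S_{2j}((1-2\theta_j)\delta)\,S_{2j}(\theta_j\delta),\qquad\theta_j=(2-2^{1/(2j+1)})^{-1}. \]
The Taylor series in $\delta$ of $S_{2j}(\delta)$ and of the time-$\delta$ map of $\sum_{|k|\le n}X_k$ agree through order $2j$.

In $S_{2m}(\delta)$, each field is used $O_m(1)$ times, for times $O_m(\delta)$. So $S_{2m}(\delta)$ is obtained by integrating $\delta$ times a time-dependent field, whose $C^j$ norm has time integral $O_m(M_j)$. By Gronwall's inequality, for $|\delta|\le1$ each derivative of $S_{2m}(\delta)$ in $(\delta,\tau,z)$ is bounded independently of $n$. By Taylor's formula, $S_{2m}(1/n)$ is within $O(n^{-m-1})$ of the exact time-$1/n$ map in $C^r$, and both maps are within $O(1/n)$ of the identity in $C^{r+1}$. Hence their $n$-th iterates differ by $O(n^{-m})$ in $C^r$.

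Start at $\tau=0$, and let $F_n$ be the $z$-component of $S_{2m}(1/n)^n$. It satisfies (1). It has $O(n^3)$ factors, which move points by a total distance $O_m(M_0)$. The value of $\tau$ in each factor does not depend on $z$. So each factor is conjugate by a rotation to a vertical shear, whose function is bounded in $C^r$. Finally, a rotation by an angle $|\alpha|\le\pi/2$ is a product of three linear shears, with coefficients of modulus $|\tan(\alpha/2)|$ and $|\sin\alpha|$. Thus every rotation is a product of six shears with coefficients in $[-1,1]$. Substituting these products gives (2) and (3).
\end{proof}

\subsection{Exact renormalization}

\begin{lem}\label{renorm}
Let $f\in\G$ and $r\ge2$. There are maps $G\in\G$, arbitrarily $C^r$ close to the identity, with the following property. For some $q\geq1$ and some embedding $\iota:D_1\to\D$ of constant Jacobian, the discs $G^j\iota(D_1)$, $0\le j<q$, are disjoint, and $G^q\iota=\iota f$ on $D_1$.
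\end{lem}
\begin{proof}
The annulus $\R/\Z\times[-1,1]$ embeds in $\D$ with constant Jacobian, so it is enough to work with maps supported in its interior. Apply Lemma \ref{shears} with $m=3r(r+2)^2+1$. By inserting identity maps, we may assume that $F_n$ is composed of an even number $J\asymp n^3$ of shears, alternately vertical and horizontal. Implied constants below do not depend on $n$, which will be large.

Fix a smooth $2$-periodic function $\vartheta$ with values in $[0,1]$, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,3/2]$. Put
\[ v_1=\theta J^{-(r+2)},\qquad\eta=\theta J^{-(r+2)^2},\qquad v(x)=\eta+(v_1-\eta)\vartheta(Jx), \]
where $\theta\in[1/2,1]$ is chosen so that $q=\int_0^1dx/v$ is an integer. Let $\Phi$ be the time-one map of $v(x)y\chi(y)$, where $\chi\in C_c^\infty(-1,1)$ equals $1$ on $[-9/10,9/10]$. Then $\|\Phi-\id\|_{C^r}=O(v_1J^{r+1})=O(1/J)$.

The circle contains $J$ zones of length $1/(2J)$, on which alternately $v\equiv v_1$ and $v\equiv\eta$. The time needed to cross any of them tends to infinity with $n$. Choose $x_0$ in (\ref{tY}) so that $\{-1\le t\le2\}$ lies in the first zone. For $z\in D_R$, let $\iota(z)$ be the point with $(t,Y)=z/(4R)$. The map $\iota$ is affine in $(x,y)$, with $\|D\iota\|\le1$ and $\|D\iota^{-1}\|=O(1/\eta)$.

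Conjugate the shears by the dilation $z\mapsto z/(4R)$, and install the $i$-th one in the $i$-th zone by Lemma \ref{channel}. A vertical shear becomes a kick with $t_0\in\Z$, the first with $t_0=1$, and a horizontal shear becomes a drift. The functions $B'$ and $C'$ are prescribed only on $[-1/4,1/4]$, so $B$ and $C$ can be taken bounded in $C^{r+1}$. The modifications have disjoint supports, and $C^r$ size $O(\eta v_1^{-r-1}+\eta J^{r+1})=O(1/J)$. Call the resulting map $G_0$. By Lemma \ref{shears}(2), the label of an orbit starting in $\iota(D_3)$ stays in $D_{1/4}$, and it undergoes the shears in order. The orbit therefore first returns to $\iota(D_R)$ at time $q$, and
\[ G_0^q\iota=\iota F_n\quad\text{on }D_3. \]

The map $F_n^{-1}f$ is within $O(n^{-m})$ of the identity in $C^r(D_2)$. Cutting off its generating function gives an area-preserving map $K$, supported in $D_2$ and equal to $F_n^{-1}f$ on $D_1$, with $\|K-\id\|_{C^r}=O(n^{-m})$. By the choice of $m$,
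\[ \|\iota K\iota^{-1}-\id\|_{C^r}=O(\eta^{-r}n^{-m})=O(1/n). \]
So $G=G_0\circ\iota K\iota^{-1}$ tends to the identity in $C^r$. On $D_1$ we have $G^q\iota=\iota F_nK=\iota f$. Every point of $\iota(D_1)$ first returns to that disc at time $q$, so the first $q$ iterates of the disc are disjoint.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nearid}]
Take $f$ and $f_k$ from Proposition \ref{echo}. Any neighborhood of the identity contains a $C^r$ ball for some $r$, and hence contains a map $G$ as in Lemma \ref{renorm}. Put $G_k=G\circ\iota f^{-1}f_k\iota^{-1}$, so that $G_k\to G$. The set $U=\bigcup_{j<q}G^j\iota(D_1)$ is invariant under each $G_k$, and $G_k=G$ outside $U$. Since $G_k^q\iota=\iota f_k$, we have $\Lambda(G_k,U)=|\det D\iota|\,\Lambda(f_k)$, and likewise for $G$ and $f$. So
\[ \Lambda(G)-\Lambda(G_k)\to|\det D\iota|\,\Lambda(f)>0.\qedhere \]
\end{proof}

\section{Realization of return maps by conformal metrics}\label{realsec}

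Let $\gamma:[0,L]\to M$ be a prime closed geodesic of $g$, parametrized by arc length. It has finitely many multiple points. Let $\Omega$ be the set of $t\in(0,L)$ for which $\gamma(t)$ is not one of them. Normal Jacobi fields are the solutions of $y''+K(t)y=0$, where $K$ is now the curvature along $\gamma$. Write the solution with initial data $z=(y(0),y'(0))$ as $\omega_0(t)\cdot z$. The Wronskian identity $\omega_0\wedge\omega_0'=1$ shows that the angle $\arg\omega_0(t)$ has positive derivative.

\begin{deffo}
We call $\gamma$ \emph{focusing} if every normal Jacobi field vanishes at some time in $\Omega$. Equivalently, every line through $0$ in $\R^2$ contains $\omega_0(t)$ for some $t\in\Omega$.
\end{deffo}

In Fermi coordinates along $\gamma$ we have $g=E(t,y)^2dt^2+dy^2$, with $E=1-K(t)y^2/2+O(y^3)$. As a section of the geodesic flow we take the unit covectors close to that of $\gamma$ and based on $\{t=0\}$. It has coordinates $(y,p)$, where $p$ is the momentum dual to $y$, and the return map preserves $dy\wedge dp$.

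\begin{prop}\label{realize}
Let $\gamma$ be focusing and let $\delta>0$ be sufficiently small. Let $P$ be the return map of $g$ in the coordinates $z=(y,p)/\delta$. For every $C^\infty$ neighborhood $\mathcal U$ of $g$, there are a neighborhood $\mathcal N$ of the identity in $\G$ and a continuous map $\mathcal N\to\mathcal U$, $G\mapsto g_G$, such that
\begin{enumerate}
\item $g_G$ is conformal to $g$, and equals $g$ near the base of the section;
\item the first return map of $g_G$ equals $P\circ G$ on $\D$.
\end{enumerate}
\end{prop}

We use the Nash--Moser theorem in the following form.

\begin{thm}[{\cite[Theorem III.1.1.3]{Hamilton}}]\label{NM}
Let $\mathcal F$ be a smooth tame map from a neighborhood of $0$ in a tame Fr\'echet space to a tame Fr\'echet space. Suppose that $D\mathcal F$ has a smooth tame family of right inverses. Then $\mathcal F$ has a smooth tame right inverse defined on a neighborhood of $\mathcal F(0)$.
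\end{thm}

Smooth functions on a closed disc form a tame space. Products, compositions, inverses of diffeomorphisms, differentiation, integration in some of the variables, and extension from a disc are smooth tame operations \cite[Part II]{Hamilton}. So is the passage from a vector field to its flow over a compact time interval. Indeed, Gronwall's inequality and interpolation give the tame estimates, and derivatives with respect to the field are given by variation of constants.

\subsection{The linearized problem}
Let $\gamma$ be focusing. Choose $\beta\in C_c^\infty(\Omega)$ such that
\begin{equation}\label{partition}
\sum_{t\,:\,\omega_0(t)\parallel\xi}\beta(t)=1\qquad\text{for all }\xi\in\R^2\setminus\{0\}.
\end{equation}
To do so, take by compactness a non-negative function for which all these sums are positive. The sum is a smooth function of the direction of $\xi$, and we divide by its value at $\xi=\omega_0(t)$. Put $b=1+5\max|\omega_0|$, and fix $\zeta\in C_c^\infty(\Omega\times(-b-1,b+1))$ equal to $1$ on $\supp\beta\times[-b,b]$. Let $\Delta$ be a closed disc in the $(t,y)$-plane containing $\supp\zeta$.

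For $u\in C^\infty(\Delta)$, consider the metric
\[ g^u=\exp\big(2\delta^2(\zeta u)(t,y/\delta)\big)\,g. \]
For small $\delta$, each point of $M$ in the support of the exponent has just one pair of Fermi coordinates in $[0,L]\times[-(b+1)\delta,(b+1)\delta]$. This is because $\zeta$ is compactly supported over $\Omega$. So $g^u$ is a smooth metric on $M$, given by this formula throughout that tube, and it equals $g$ near the base of the section.

Parametrize the geodesics near $\gamma$ by $t$, and from now on write $(y,p)$ for the coordinates divided by $\delta$. Solving the unit energy relation for the momentum dual to $t$, we see that these geodesics are the trajectories of the Hamiltonian
\[ \mathcal H_u(t,y,p)=\delta^{-2}\Big(1-E(t,\delta y)\sqrt{e^{2\delta^2(\zeta u)(t,y)}-\delta^2p^2}\Big). \]
As $\delta\to0$, this converges in $C^\infty$ on compact sets to $\frac12(p^2+K(t)y^2)-\zeta u$. Its derivative in the direction $\dot u$ is $-\mu\zeta\dot u$, where the factor $\mu$ tends to $1$ in $C^\infty$. Let $\vp_u^t$ be the flow from time $0$ to time $t$. For $z\in D_5$, let $y_u(t,z)$ and $\mu_u(t,z)$ be the values of $y$ and $\mu$ along the trajectory of $z$. By taking first $\delta$ and then $u$ small, we can make
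\begin{equation}\label{close}
y_u(t,z)-\omega_0(t)\cdot z\qquad\text{and}\qquad\mu_u(t,z)-1
\end{equation}
as small as we wish in any given $C^j$ norm. In particular $|y_u|\le b$.

The return map of $g^u$ is $\vp_u^L$. It is the first return, because $\gamma$ is prime and $\delta$ is small. Let $\mathcal F(u)$ be the generating function of $G_u=P^{-1}\vp_u^L$, restricted to $D_2$ and normalized to vanish at $0$. Then $\mathcal F$ is a smooth tame map from a neighborhood of $0$ in $C^\infty(\Delta)$ to the tame space $\{W\in C^\infty(D_2):W(0)=0\}$, and $\mathcal F(0)=0$.

For $z=(y,p)$ with $G_u(z)=(y',p')$, put $\pi_u(z)=(y,p')$. The map $\pi_u$ is close to the identity. By variation of constants, the derivative of $G_u$ in the direction $\dot u$ is $DG_u\cdot X_k$ with $k=-I_u\dot u$, where
\[ I_u\dot u(z)=\int_0^L(\zeta\dot u)(t,y_u(t,z))\,\mu_u(t,z)\,dt. \]
So (\ref{HJ}) gives
\begin{equation}\label{DF}
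D\mathcal F(u)\dot u=-(I_u\dot u)\circ\pi_u^{-1}+\text{const}.
\end{equation}
The operator $I_u$ is a generalized Radon transform. We invert it by the classical filtered parametrix, as in Beylkin \cite{Beylkin}, while keeping track of tame estimates.

\subsection{A tame right inverse}
Let $e(z,z',\xi)$ be a smooth function of $z,z'\in\R^2$ and $\xi/|\xi|\in S^1$, supported in $D_4\times D_4\times S^1$. Define
\[ T_ek(z)=(2\pi)^{-2}\iint \exp(i\xi\cdot(z-z'))\,e(z,z',\xi)\,k(z')\,dz'\,d\xi. \]
Let $\|k\|_s$ be the sum of the $L^2$ norms of the derivatives of $k$ of order at most $s$. Let $H^\infty$ be the space of functions on $\R^2$ for which all these norms are finite.

\begin{lem}\label{psido}
There is $c_0>0$ such that $1+T_e$ is invertible on $H^\infty$ whenever $\|e\|_{C^5}<c_0$. On this set, $(e,k)\mapsto(1+T_e)^{-1}k$ is a smooth tame map.
\end{lem}
\begin{proof}
Write $e$ as a Fourier integral in $(z,z')\in\R^4$. Its transform at frequency $\nu$ is $O(\|e\|_{C^5}(1+|\nu|)^{-5})$, uniformly in $\xi$. This expresses $T_e$ as an integral of Fourier multipliers, composed on both sides with multiplications by characters. So $\|T_e\|_{L^2\to L^2}=O(\|e\|_{C^5})$, which is at most $1/2$ for suitable $c_0$.

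Integration by parts gives $\partial_iT_e=T_e\partial_i+T_{(\partial_{z_i}+\partial_{z_i'})e}$, and hence
\[ \|T_ek\|_s\le\tfrac12\|k\|_s+C_s\sum_{j=1}^s\|e\|_{C^{5+j}}\|k\|_{s-j}. \]
Thus $T_e$ is a contraction for the equivalent norm $\sum_{j\le s}\theta^j\|k\|_j$ when $\theta>0$ is small, and $1+T_e$ is invertible on each Sobolev space. If $(1+T_e)k'=k$, then
\[ \|k'\|_s\le2\|k\|_s+2C_s\sum_{j=1}^s\|e\|_{C^{5+j}}\|k'\|_{s-j}. \]
Induction on $s$ and the interpolation inequalities give the tame estimate
\[ \|k'\|_s\le C_s'\big(\|k\|_s+\|e\|_{C^{5+s}}\|k\|_0\big). \]
The map $(e,k)\mapsto T_ek$ is bilinear and tame. So the resolvent identity shows that the inverse is smooth in $e$, with derivative $-(1+T_e)^{-1}T_{\dot e}(1+T_e)^{-1}$, and that all its derivatives are tame.
\end{proof}

\begin{lem}\label{rightinv}
For small $\delta$, and $u$ near $0$, there is a smooth tame family of linear maps $V_u:H^\infty\to C^\infty(\Delta)$ with $I_uV_uk=k$ on $D_3$.
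\end{lem}
\begin{proof}
Fix a cutoff $\chi$ supported in the interior of $D_4$ and equal to $1$ on $D_3$. Put
\[ R_uk(t,y)=(2\pi)^{-2}\beta(t)\int_\R|\rho|\int\exp\big(i\rho(y-y_u(t,z'))\big)\chi(z')k(z')\,dz'\,d\rho. \]
Up to the factor $\beta(t)/2\pi$, this is the multiplier $|D_y|$ applied to the push-forward of $\chi k\,dz'$ under $y_u(t,\cdot)$. By (\ref{close}), the map $z'\mapsto(y_u(t,z'),\,\omega_0(t)\wedge z')$ is an embedding of $D_5$. The push-forward is computed by composing with its inverse, multiplying by a Jacobian, and integrating out the second variable. Hence $(u,k)\mapsto R_uk\in C^\infty(\Delta)$ is smooth tame.

For $z,z'\in D_4$, write
\[ y_u(t,z)-y_u(t,z')=\omega(t,z,z')\cdot(z-z'),\qquad\omega=\int_0^1\nabla_zy_u(t,z'+\theta(z-z'))\,d\theta. \]
By (\ref{close}), $\omega$ is close to $\omega_0$, so $\omega\wedge\partial_t\omega$ is close to $1$. Since $\zeta(t,y_u(t,z))=1$ for $t\in\supp\beta$,
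\[ I_uR_uk(z)=(2\pi)^{-2}\iiint\exp\big(i\rho\,\omega\cdot(z-z')\big)\,|\rho|\,\beta(t)\mu_u(t,z)\chi(z')k(z')\,dz'\,d\rho\,dt. \]
For fixed $z$ and $z'$, substitute $\xi=\rho\,\omega(t,z,z')$. This substitution is finite-to-one for $\rho\neq0$, and $d\xi=|\rho|\,(\omega\wedge\partial_t\omega)\,d\rho\,dt$. To justify the change in the order of integration, insert the factor $\exp(-\ve|\rho\,\omega|^2)$ and let $\ve\to0$. Integration by parts in $z'$ gives rapid decay in $\rho$, and in $\xi$, uniformly in $\ve$. We obtain $\chi I_uR_uk=\chi^2k+T_{e_u}k$, where
\[ e_u(z,z',\xi)=\chi(z)\chi(z')\Bigg(\sum_{t\,:\,\omega(t,z,z')\parallel\xi}\frac{\beta(t)\mu_u(t,z)}{\omega\wedge\partial_t\omega}-1\Bigg). \]

Since $t\mapsto\arg\omega(t,z,z')$ is a diffeomorphism onto its image, we may use it as a variable in place of $t$. The sum is then the $\pi$-periodization of a smooth compactly supported function of this variable. So $e_u$ is smooth, and depends on $u$ in a smooth tame way. If the functions (\ref{close}) vanished, $e_u$ would vanish by (\ref{partition}). Hence $\|e_u\|_{C^5}<c_0$ for small $\delta$ and $u$. On $D_3$ we have $I_uR_uk=(1+T_{e_u})k$, so we may take $V_u=R_u(1+T_{e_u})^{-1}$.
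\end{proof}

\begin{proof}[Proof of Proposition \ref{realize}]
Fix $\delta$ as in Lemma \ref{rightinv}. Let $W\mapsto\widetilde W$ be a tame linear extension operator from $D_2$ to $\R^2$, and let $\chi$ be the cutoff used above. Since $\pi_u^{-1}(D_2)\subset D_3$, formula (\ref{DF}) shows that
\[ W\mapsto-V_u\big(\chi\cdot\widetilde W\circ\pi_u\big) \]
is a smooth tame family of right inverses of $D\mathcal F(u)$. Restrict $\mathcal F$ to a neighborhood of $0$ on which $g^u\in\mathcal U$, and apply Theorem \ref{NM}. For $G\in\G$ near the identity we get a function $u(G)$, continuous in $G$, such that $G_{u(G)}$ and $G$ have the same generating function on $D_2$. These two maps then agree on $\D$, and we put $g_G=g^{u(G)}$.
\end{proof}

\section{Applications to geodesic flows}\label{applsec}

We call a fixed point, or a closed geodesic, \emph{elliptic} if its eigenvalues are not real. This is an open condition.

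\subsection{Focusing elliptic geodesics}

We use the following special case of the perturbation theorem of Klingenberg and Takens.

\begin{fact}[\cite{KT}]\label{KTfact}
If $\gamma$ is a prime elliptic closed geodesic, then after an arbitrarily $C^\infty$ small change of the metric, its return map has no resonance of order at most $4$ and has non-zero first Birkhoff coefficient.
\end{fact}

\begin{lem}\label{prepare}
A metric with a non-hyperbolic closed geodesic is a $C^\infty$ limit of metrics having a prime closed geodesic which is elliptic and focusing.
\end{lem}
\begin{proof}
Let $\gamma$ be prime and non-hyperbolic. For $\nu\in C_c^\infty(\Omega)$, the conformal factor $\exp(-\nu(t)y^2)$, cut off in $y$, keeps $\gamma$ a unit speed geodesic and replaces $K(t)$ by $K(t)+\nu(t)$. The first variation of the linearized return map is generated by the quadratic form $\frac12\int\nu(t)(\omega_0(t)\cdot z)^2dt$. As $\arg\omega_0$ is strictly increasing, every quadratic form arises in this way. So we can move the linearized return map freely in a neighborhood of its value in $\mathrm{SL}_2(\R)$.

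Use this to make $\gamma$ elliptic, apply Fact \ref{KTfact}, and then make the rotation number $\alpha$ irrational. In a suitable complex area-preserving coordinate, the return map is now
\[ P(z)=\exp\big(2\pi i(\alpha+\tau|z|^2)\big)z+O(|z|^4),\qquad\tau\ne0. \]

We next find long non-hyperbolic closed geodesics, by Birkhoff's classical argument. Take continued fraction convergents $p/q$ of $\alpha$ for which $p/q-\alpha$ has the sign of $\tau$, and define $\varrho>0$ by $\tau\varrho^2=p/q-\alpha$. Then $q\varrho^2\to0$. The map $\hat P(z)=P(\varrho z)/\varrho$ satisfies
\[ \hat P(z)=e^{2\pi ip/q}\big(z+\varrho^2\Xi(z)+O(\varrho^3)\big),\qquad\Xi(z)=2\pi i\tau(|z|^2-1)z, \]
in $C^2(D_3)$. Since $\Xi$ commutes with rotations,
\[ \hat P^q=\id+q\varrho^2\,(\Xi+o(1))\quad\text{in }C^1(D_2). \]

In the annulus $1/2\le|z|\le2$, the points whose argument is preserved by $\hat P^q$ therefore form a radial graph near the unit circle. Its image is a radial graph enclosing the same area. So the two graphs meet, and they meet at a fixed point of $\hat P^q$. The displacement $\hat P^q-\id$ has winding number one on both boundary circles, so the total fixed point index in the annulus is zero. A hyperbolic fixed point would have eigenvalues near $1$, and hence index $-1$. So some fixed point of $\hat P^q$ in the annulus is non-hyperbolic. Its minimal period under $\hat P$ tends to infinity with $q$, since $\hat P$ tends to an irrational rotation. We have found prime non-hyperbolic closed geodesics $\gamma'$ of arbitrarily large length, with initial vectors tending to that of $\gamma$.

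Along $\gamma$, traversed repeatedly, $\arg\omega_0$ is unbounded. Otherwise its limit would give a real eigendirection. So it increases by more than $2\pi$ on some interval $[0,T]$. Choose $\gamma'$ of length $L'>T$, so close to $\gamma$ on $[0,T]$ that the same holds for $\gamma'$. Make $\gamma'$ elliptic as in the first paragraph. Every normal Jacobi field along $\gamma'$ has at least two zeros in $(0,L')$, and this persists under small perturbations.

It remains to arrange that no two of the finitely many multiple times of $\gamma'$ in $(0,L')$ are conjugate, for then $\gamma'$ is focusing. Choose $\nu\ge0$, supported away from these times and positive somewhere between any two consecutive ones, and add $\ve\nu$ to the curvature along $\gamma'$. For small $\ve>0$, non-conjugate pairs remain non-conjugate. Conjugate pairs cease to be conjugate, by the strict form of Sturm's comparison theorem.
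\end{proof}

\subsection{Periodic discs}
The existence of discs of periodic points near an elliptic point, after perturbation, goes back to Gelfreich and Turaev \cite{GT}. We include a short proof of the local statement that we need.

\begin{lem}\label{spot}
Let $P:\D\to\R^2$ be an area-preserving embedding with an elliptic fixed point at $0$. Every neighborhood of the identity in $\G$ contains a map $G$ for which there are a closed round disc $D$ and $q\ge1$ as follows. The discs $(PG)^j(D)$, $0\le j<q$, are disjoint and contained in $\D$, and $(PG)^q=\id$ on $D$.
\end{lem}
\begin{proof}
Fix $r$. We precompose $P$ with finitely many elements of $\G$, each arbitrarily $C^r$ small, and keep the name $P$. First make the rotation number at $0$ irrational. By the Birkhoff normal form, in suitable local area-preserving coordinates $P$ agrees with a map $z\mapsto\exp(2\pi i\,a(|z|^2))z$ up to an error $O(|z|^{r+2})$. Cutting off the generating function of the correction at a small scale makes the two maps equal near $0$. Adding a small twist, we may assume that $a$ is not constant. Choose a circle in this region on which $a'\ne0$ and $a$ is rational, with denominator $q_0$.

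In action-angle coordinates centered at a point $z_0$ of this circle, $P^{q_0}$ is the time-one map of a Hamiltonian $k(I)$ with $k(0)=k'(0)=0\ne k''(0)$. Write $k=\pm\xi_2^2/2$ for a local coordinate $\xi_2(I)$, and put $\xi_1=\theta/\xi_2'(I)$, where $\theta$ is the angle. These coordinates preserve area, and $P^{q_0}(\xi)=(\xi_1\pm\xi_2,\xi_2)$ near $z_0$. Precompose $P$ with a map which is supported away from the rest of the orbit of $z_0$, and which equals $(\xi_1,\xi_2\mp\ve\xi_1)$ near $z_0$. Take $\ve=2-2\cos(2\pi/n)$ with $n$ large. Then $P^{q_0}$ is linear near $z_0$, with trace $2\cos(2\pi/n)$. So all points near $z_0$, other than $z_0$, have minimal period $q=nq_0$. Let $D$ be a small disc about one of them.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal U$ be an open neighborhood of $g$. By Lemma \ref{prepare}, we may assume that $g$ has a focusing elliptic closed geodesic. Take $\delta$, $P$ and an open set $\mathcal N$ from Proposition \ref{realize}, and then $G\in\mathcal N$, $D$ and $q$ from Lemma \ref{spot}. Apply Proposition \ref{nearid} and conjugate by a similarity. This gives maps $F$ and $F_k\to F$, supported in the interior of $D$, such that $GF$ and all the $GF_k$ lie in $\mathcal N$ and
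\begin{equation}\label{drop}
\limsup_k\Lambda(F_k,D)<\Lambda(F,D).
\end{equation}
Put $g_*=g_{GF}$ and $g_k=g_{GF_k}$. These metrics lie in $\mathcal U$ and are conformal to one another, and $g_k\to g_*$ in $C^\infty$.

Identify the unit tangent bundles by rescaling vectors, and use the unnormalized Liouville volumes. The flows and the volume forms converge in $C^\infty$. The set $U=\bigcup_{j<q}(PG)^j(D)$ is invariant under the return map $PGF_k$ of $g_k$, and $(PGF_k)^q=F_k$ on $D$. Let $\mathcal T_k$ be the union of the $g_k$-orbits through $U$, and let $\tau_k$ be the return time on $U$. Define $\mathcal T_*$ and $\tau_*$ in the same way for $g_*$.

In flow box coordinates, the Liouville volume is $\delta^2\,dz\,ds$, where $s$ is the flow time. The top exponent of the flow is that of the return map divided by the Birkhoff average $\bar\tau_k$ of $\tau_k$. As $\lambda(PGF_k,\cdot)/\bar\tau_k$ is an invariant function,
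\[ \Lambda(\phi_1^{g_k},\mathcal T_k)=\delta^2\int_U\frac{\lambda(PGF_k,z)}{\bar\tau_k(z)}\,\tau_k(z)\,dz=\delta^2\Lambda(PGF_k,U)=\delta^2\Lambda(F_k,D). \]
In the same way, $\Lambda(\phi_1^{g_*},\mathcal T_*)=\delta^2\Lambda(F,D)$.

The perturbations also affect the geodesics outside $\mathcal T_k$, but these cannot make up for the loss. Indeed, $\tau_k\to\tau_*$ uniformly. So the sets $\mathcal T_k$ eventually lie in any given neighborhood of the compact set $\mathcal T_*$, and their volumes $\delta^2\int_U\tau_k$ converge to its volume. Hence the volume of $\mathcal T_*\setminus\mathcal T_k$ tends to zero. Lemma \ref{usc}, applied to the complements, gives
\[ \limsup_k\Lambda(\phi_1^{g_k},\mathcal T_k^c)\le\Lambda(\phi_1^{g_*},\mathcal T_*^c). \]
Add the two contributions, use (\ref{drop}), and divide by the total volumes, which converge. By Theorem \ref{pesinformula}, $\limsup_kh(g_k)<h(g_*)$.
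\end{proof}

For Theorem \ref{dichotomy} we need two published results. Both concern the space of smooth metrics on $M$ with the $C^2$ topology.

\begin{thm}[{\cite{CM}}]\label{CMthm}
There is an open and dense set of metrics, each of which has a non-hyperbolic closed geodesic or an Anosov geodesic flow.
\end{thm}

\begin{thm}[\cite{Klingenberg,Ruggiero}]\label{Rthm}
The set of metrics with Anosov geodesic flow is the interior of the set of metrics without conjugate points.
\end{thm}

\begin{proof}[Proof of Theorem \ref{dichotomy}]
The Anosov metrics form a $C^2$ open set. On it we have $h(g)=\int\log\|D\phi_1^g|_{E^u}\|\,dm_g$, and the unstable bundle $E^u$ depends continuously on $g$. So (1) implies (2).

Conversely, suppose that $h$ is continuous at every point of a $C^2$ open set $\mathcal V$ containing $g$. By Theorem \ref{main}, no metric in $\mathcal V$ has a non-hyperbolic closed geodesic. By Theorem \ref{CMthm}, Anosov metrics are then $C^2$ dense in $\mathcal V$. They have no conjugate points, and the existence of conjugate points is a $C^2$ open condition. So no metric in $\mathcal V$ has conjugate points, and $g$ is Anosov by Theorem \ref{Rthm}.

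The last assertions follow because every surface carries metrics with conjugate points, while the sphere and the torus carry no Anosov metric \cite{Klingenberg}.
\end{proof}

\end{document}
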